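# On the Griffiths conjecture, truncated counting functions, and ramified coverings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Griffiths' conjectural Second Main Theorem for entire curves is equivalent to Vojta's strengthening of it, in which the counting function is truncated at level one and the domain is any finite ramified covering of $\mathbb C$. Both follow from the special case of Griffiths' conjecture in which there is no divisor. Exceptional sets of radii are taken to have finite logarithmic measure. The analytic part of the proof constructs approximate roots of meromorphic functions of arbitrary growth.

---

Value distribution theory in higher dimensions is organized around the following conjecture. The notation is recalled in Section 1. Throughout, $\le_{\rm exc}$ means that an inequality holds for all $r\ge1$ outside a set of finite logarithmic measure.

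**Conjecture 0.1** (Griffiths [G]). *Let $X$ be a smooth complex projective variety, $D$ a simple normal crossings divisor on $X$, $\mathcal A$ an ample line sheaf, and $\epsilon>0$. Every holomorphic map $f\colon\mathbb C\to X$ with Zariski-dense image satisfies*
$$m_f(D,r)+T_{K_X,f}(r)\le_{\rm exc}\epsilon\,T_{\mathcal A,f}(r)+O(\log r).$$

Vojta proposed a stronger statement, the counterpart of his generalized abc conjecture for algebraic points; see [Vo 1] and [Vo 3].

**Conjecture 0.2.** *Let $X$, $D$, $\mathcal A$, and $\epsilon$ be as above, and let $p\colon Y\to\mathbb C$ be a connected finite ramified covering. Every holomorphic map $f\colon Y\to X$ with Zariski-dense image satisfies*
$$T_{K_X+D,f}(r)\le_{\rm exc}N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)+\epsilon\,T_{\mathcal A,f}(r)+O(\log r).$$

On a given variety, the second conjecture goes far beyond the first. When $\dim X=1$, Conjecture 0.1 is the classical Second Main Theorem, whereas Conjecture 0.2 with moving targets is a theorem of Yamanoi [Ya]. For hyperplanes in $\mathbb P^n$, Conjecture 0.1 is Cartan's theorem, but Cartan's argument truncates only at level $n$. Level one has been reached on semiabelian varieties [NWY]. For recent results on surfaces, see [GHX] and [S]. A proof of Vojta's arithmetic conjecture has been announced [O], but the conjectures above remain open in higher dimensions.

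We prove that the gap between them disappears when all varieties are considered together. It is even enough to assume the following special case.

**Conjecture A.** *Conjecture 0.1 holds when $D=0$.*

**Theorem 0.3.** *Assume Conjecture A. Let $X$, $D$, $\mathcal A$, $\epsilon$, $p$, and $f$ be as in Conjecture 0.2. Let $\mathcal L$ be a line sheaf admitting a nonzero map to $\Omega^q_X(\log D)$ for some $q\ge1$. Then*
$$T_{\mathcal L,f}(r)\le_{\rm exc}N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)+\epsilon\,T_{\mathcal A,f}(r)+O(\log r).\tag{0.3.1}$$

Taking $q=\dim X$ gives:

**Corollary 0.4.** *Conjectures 0.1, 0.2, and A are equivalent.*

We do not prove Conjecture A itself. Also, these conjectures are often stated with exceptional sets of finite Lebesgue measure. That form of Conjecture A implies ours, but our conclusion is only for logarithmic measure.

The closest earlier results are arithmetic. Vojta [Vo 1] obtained truncated inequalities from untruncated ones by passing to ramified covers. That argument takes algebraic points, which correspond to arbitrary coverings $Y$, as part of its hypothesis. In [Vo 2] he deduced the abc conjecture from his conjecture for rational points. He recorded the $n$th-power parts of the integers as additional coordinates, and used a torus action to deal with the exceptional set. With no divisor, his argument gives exponent $24+\epsilon$ in place of $1+\epsilon$. Section 3 uses these two devices, in a form which works on every variety and keeps the coefficient equal to one.

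The passage from $\mathbb C$ to $Y$ needs another ingredient. The symmetric functions of $f$ define an entire curve, but we have no control over its Zariski closure $W$, and an inequality for $K_W$ alone is too weak. We therefore bound every subsheaf of $\Omega^1_W$. This uses the algebraicity theorem for foliations of Campana and Păun [CP], which extends work of Miyaoka, Bost, and Bogomolov–McQuillan.

Section 1 fixes notation. Section 2 constructs the auxiliary functions, and Section 3 uses them to prove the truncated inequality on $\mathbb C$. Section 4 treats subsheaves of the cotangent sheaf. Theorem 0.3 is proved in Section 5, and Section 6 gives some consequences.

## §1. Notation and definitions

Varieties are irreducible and projective over $\mathbb C$. Let $p\colon Y\to\mathbb C$ be a proper holomorphic map of degree $d$ from a connected Riemann surface. For a divisor $\nu$ and a function $u$ on $Y$, put
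$$N(\nu,r)=\frac1d\sum_{y}\nu(y)\log^+\frac{r}{\max\{1,|p(y)|\}},\qquad
m(u,r)=\frac1d\int_0^{2\pi}\sum_{p(y)=re^{i\theta}}u(y)\,\frac{d\theta}{2\pi}.$$

Let $f\colon Y\to X$ have Zariski-dense image, and let $E$ be a Cartier divisor on $X$. We write $m_f(E,r)=m(u,r)$, where $u$ is the pull-back of a Weil function for $E$, and
$$T_{E,f}(r)=m_f(E,r)+N(f^*E,r).$$
Up to $O(1)$, this depends only on $\mathcal O(E)$ and is additive and functorial. If $E$ is effective, we choose $u\ge0$ and put $N^{(1)}_f(E,r)=N((f^*E)_{\rm red},r)$. The counting function of the ramification divisor of $p$ is $N_{{\rm Ram},p}$, and the characteristic of a meromorphic function $\phi$ is $T_\phi$. On $\mathbb C$ we write $\|u\|_r=m(|u|,r)$.

Fix a positive function $T(r)$ with $T(r)/\log r\to\infty$. Fix also an ultrafilter $\mathcal U$ on $[1,\infty)$ containing the complement of every set of finite logarithmic measure. Both will be chosen in Section 5. Put
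$$\langle F\rangle=\lim_{\mathcal U}F(r)/T(r).$$
The meromorphic functions $\phi$ on $\mathbb C$ for which $h(\phi):=\langle T_\phi\rangle$ is finite form a field $\mathcal M$.

**Definition 1.1.** An **admissible variety** is a variety $W$ together with a holomorphic map $g\colon\mathbb C\to W$ with Zariski-dense image, such that $g^*\mathbb C(W)\subseteq\mathcal M$. For a Cartier divisor or line sheaf $E$ on $W$, put $\deg E=\langle T_{E,g}\rangle$.

Every projective model of a finitely generated extension of $\mathbb C$ inside $\mathcal M$ is admissible. The degree is finite, additive, and compatible with pull-back. It is nonnegative on effective divisors and on ample line sheaves. Conjecture A implies that
$$\deg K_W\le0\quad\text{for every smooth admissible }W.\tag{1.2}$$

**Definition 1.3.** A **local function** is a pair $\lambda=(\nu,u)$, where $\nu$ is a divisor on $\mathbb C$ and $u$ is a real function integrable on each circle $|z|=r$. Sums, minima, and positive and negative parts are taken pointwise in each entry. For $\lambda\ge0$ put
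$$I(\lambda)=\langle N(\nu,r)+m(u,r)\rangle.$$
We write $\lambda\lesssim\lambda'$ if $I((\lambda-\lambda')^+)=0$, and $\lambda\approx\lambda'$ if this holds in both directions.

An effective Cartier divisor $E$ on an admissible variety gives a local function $\lambda_E$, consisting of $g^*E$ and the pull-back of a Weil function. It satisfies $I(\lambda_E)=\deg E$. A function $\phi\in\mathcal M^\times$ gives
$$v(\phi)=(\operatorname{div}\phi,\,-\log|\phi|),\qquad I(v(\phi)^+)=I(v(\phi)^-)=h(\phi).$$

## §2. Approximate roots of meromorphic functions

The results of this section are unconditional. The first lemma is related to Yulmukhametov's approximation of subharmonic functions [Yu] and to Miles' quotient representations [M]. We give a direct proof, with no restriction on growth.

**Lemma 2.1.** *Let $\nu$ be an effective divisor on $\mathbb C$ and let $n\ge1$ be an integer. There are an effective divisor $\nu'$, with support disjoint from that of $\nu$, and a meromorphic function $\psi$ with divisor $\nu-n\nu'$, such that for every $\delta>0$*
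$$\bigl\|\log|\psi|\bigr\|_r\le_{\rm exc}\delta N(\nu,r)+O(\log r).$$

*Proof.* Let $S$ be the support of $\nu$. We will keep $\nu'$ disjoint from $S$. Any finite part of $\nu$ can be supplied by a polynomial factor, so we may assume that
$$\nu=\sum_{j\ge4}[a_j],\qquad 1\le|a_4|\le|a_5|\le\cdots\to\infty.$$
For $k\ge2$, the $k$th block consists of the $a_j$ with $2^k\le j<2^{k+1}$. Put $\rho_k=|a_{2^k}|$ and $\eta_k=k^{-2}$. Constants $C$ below depend only on $n$.

Choose $\lceil2^{k/2}\rceil$ equally spaced open rays from the origin which avoid $S$. Rotate each $a_j$ of the block to a point $a_j'$ on a nearest ray. On each ray, list the $a_j'$ by increasing modulus, with multiplicities, and select every $n$th one. Put
$$\psi_k(z)=\prod_j(1-z/a_j)\Big/\prod_b(1-z/b)^n,$$
where $j$ runs over the block and $b$ over the selected points. We claim that
$$\bigl\|\log|\psi_k|\bigr\|_r\le Ck2^{k/2}\bigl(1+\log^+(r/\rho_k)\bigr)\qquad(r>0),\tag{2.1.1}$$
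$$|\log\psi_k(z)|\le B_k:=Ck^22^{k/2}\qquad(|z|\le\rho_ke^{-\eta_k}),\tag{2.1.2}$$
where $\log\psi_k(0)=0$.

First consider a factor $(1-z/a_j)/(1-z/a_j')$. The angle of rotation is at most $\pi2^{-k/2}$. For $r,s>0$, the even function $\theta\mapsto\log|re^{i\theta}-s|$ has derivative at most $1/|\theta|$ in absolute value for $0<|\theta|\le\pi$. Translating it by an angle $t\in(0,\pi]$ therefore changes it by $O(t\log(2\pi/t))$ in $L^1$, uniformly in $r$ and $s$. Thus the factor contributes at most $Ck2^{-k/2}$ to (2.1.1). Differentiating along the arc of rotation shows that it contributes at most $\pi2^{-k/2}/\eta_k$ to (2.1.2). There are $2^k$ such factors.

What remains is a product over the rays. Rotate one ray to the positive real axis, and let
$$e(s)=\#\{j:a_j'\le s\}-n\,\#\{b\le s\}$$
count the points on it. Then $0\le e(s)<n$, and $e(s)=0$ for $s<\rho_k$. Integration by parts gives, for $z$ off the ray,
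$$\sum\log(1-z/a_j')-n\sum\log(1-z/b)=-\int_{\rho_k}^\infty\frac{z\,e(s)}{s(s-z)}\,ds.$$
On the disc in (2.1.2), this has absolute value at most $C/\eta_k$. The mean of $1/|s-z|$ over $|z|=r$ is at most
$$\frac C{r+s}\Bigl(1+\log\frac{r+s}{|r-s|}\Bigr).$$
Hence the mean absolute value of the integral is at most $C(1+\log^+(r/\rho_k))$. Summing over the rays proves both claims.

We next correct $\psi_k$ so that the product over $k$ converges. Let $H_k=\exp(\frac1n\log\psi_k)$. By (2.1.2), its $j$th Taylor coefficient has modulus at most $e^{B_k}(\rho_ke^{-\eta_k})^{-j}$. Its Taylor polynomial $R_k$ of degree $d_k$ therefore satisfies
$$|R_k/H_k-1|\le\frac{e^{2B_k-\eta_kd_k}}{1-e^{-\eta_k}}\qquad(|z|\le\rho_ke^{-2\eta_k}).$$
Choose $d_k\le Ck^42^{k/2}$ so that this is less than $2^{-k}$. Adding a sufficiently small general multiple of $z$ to $R_k$, we may also assume that $R_k$ has no zeros in the countable set $S$.

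The coefficient bound gives
$$\log|R_k(z)|\le Ck^42^{k/2}\bigl(1+\log^+(|z|/\rho_k)\bigr).$$
Since $R_k(0)=1$, the circular means of $\log|R_k|$ are nonnegative. So twice this bound holds for $\|\log|R_k|\|_r$. Consequently $\chi_k=\psi_k/R_k^n$ satisfies
$$|\log\chi_k(z)|\le C2^{-k}\qquad(|z|\le\rho_ke^{-2\eta_k}),\tag{2.1.3}$$
$$\bigl\|\log|\chi_k|\bigr\|_r\le C2^{2k/3}\bigl(1+\log^+(r/\rho_k)\bigr)\qquad(r>0).\tag{2.1.4}$$
By (2.1.3), the product $\psi=\prod_k\chi_k$ converges to a meromorphic function. Its divisor has the required form.

Exclude those $r$ for which $|\log(r/\rho_k)|\le2\eta_k$ for some $k$. They form a set of logarithmic measure at most $4\sum k^{-2}$. For the remaining $r$, use (2.1.3) when $r<\rho_k$ and (2.1.4) when $r>\rho_k$. This gives
$$\bigl\|\log|\psi|\bigr\|_r\le C+C\sum_{k\ge2}k^22^{2k/3}\log^+(r/\rho_k).$$
On the other hand, the points of block $k-1$ have modulus at most $\rho_k$, so
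$$N(\nu,r)\ge\sum_{k\ge3}2^{k-1}\log^+(r/\rho_k).$$
Since $k^22^{2k/3}=o(2^k)$, the lemma follows. ∎

If $\langle N(\nu,r)\rangle$ is finite, it follows that $\psi\in\mathcal M$ and
$$v(\psi)^+\approx(\nu,0),\qquad v(\psi)^-\approx(n\nu',0),\qquad h(\psi)=\langle N(\nu,r)\rangle=n\langle N(\nu',r)\rangle.\tag{2.2}$$

**Corollary 2.3.** *For $\phi\in\mathcal M^\times$ and $n\ge1$ there is a $\gamma\in\mathcal M^\times$ such that*
$$h(\gamma)\le h(\phi)/n\qquad\text{and}\qquad\bigl\langle\|\log|\phi|-n\log|\gamma|\|_r\bigr\rangle=0.$$

*Proof.* Apply Lemma 2.1 to the divisors $\nu_0$ and $\nu_\infty$ of zeros and poles of $\phi$, obtaining $\psi_0$ and $\psi_\infty$. The divisor of $\phi\psi_\infty/\psi_0$ is $n(\nu_0'-\nu_\infty')$, so this function equals $\gamma^n$ for a meromorphic function $\gamma$. The second assertion follows from (2.2). The zero divisor of $\gamma$ is at most $\nu_0'$, and so
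$$nh(\gamma)\le n\langle N(\nu_0',r)\rangle+\langle m(\log^+|1/\phi|,r)\rangle=h(\phi).\qquad∎$$

**Lemma 2.4.** *Let $F\subset\mathcal M$ be finitely generated over $\mathbb C$, and let $z_0,\dots,z_m\in\mathcal M^\times$. There are $z_0',\dots,z_m'\in\mathcal M^\times$, algebraically independent over $F$, with $v(z_i')\approx v(z_i)$.*

*Proof.* If $U(r)/\log r\to\infty$, there is a transcendental entire function $c$ with $T_c=o(U)$. Indeed, one can take $\prod(1-z/b_j)$ with $b_j$ increasing fast enough. Being transcendental, $c$ satisfies $T_c(r)/\log r\to\infty$.

Starting from $U=T$ and iterating, we get $c_1,c_2,\dots$ with $h(c_i)=0$ and $T_{c_{i+1}}=o(T_{c_i})$. They are algebraically independent over $\mathbb C$, because a function algebraic over $\mathbb C(c_{i+1},\dots,c_l)$ has characteristic $O(T_{c_{i+1}})$. Some $m+1$ of them are therefore algebraically independent over $F(z_0,\dots,z_m)$. Multiply the $z_i$ by these. ∎

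**Proposition 2.5.** *Let $E$ be an effective divisor on a smooth admissible variety $(W,g)$, and let $\delta>0$. There are an integer $n\ge1$ and functions $w,z_1,\dots,z_m\in\mathcal M$, algebraically independent over $\mathbb C(W)$, such that*
$$h(w)\le\langle N^{(1)}_g(E,r)\rangle+\delta,\qquad\sum h(z_i)\le\delta,\tag{2.5.1}$$
$$\lambda_E+v(w)^-\lesssim n\Bigl(v(w)^++\sum v(z_i)^+\Bigr).\tag{2.5.2}$$

*Proof.* Choose a very ample divisor $H\ge E$. Let $s$ be its defining section, and let $s_2,\dots,s_m$ be nonzero sections generating $\mathcal O(H)$. Put $\phi_i=g^*(s/s_i)$. The Weil function of $E$ along $g$ is at most $\sum\log^+|1/\phi_i|+O(1)$.

Given $n$, let $z_2,\dots,z_m$ be the approximate $n$th roots of the $\phi_i$ from Corollary 2.3. Let $w$ and $\nu'$ be given by Lemma 2.1 for $\nu=\lceil g^*E/n\rceil$. Let $z_1$ be given by the same lemma for the divisor $\nu'$.

We have $g^*E\le n\nu$, and the polar divisor of $w$ is $n\nu'$. This proves (2.5.2) in the first entry. In the second entry it follows from (2.2) and Corollary 2.3. Moreover,
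$$h(w)\le\langle N_g^{(1)}(E,r)\rangle+\frac{\deg E}n,\qquad h(z_1)=\frac{h(w)}n,\qquad h(z_i)\le\frac{h(\phi_i)}n\quad(i\ge2).$$
Thus (2.5.1) holds for large $n$. Finally apply Lemma 2.4, which affects neither inequality. ∎

## §3. Truncated counting functions and blowings-up

Here we turn the functions of Proposition 2.5 into coordinates on a larger variety. Keep the notation of that proposition, and let
$$V=W\times(\mathbb P^1)^{m+1}.$$
By algebraic independence, the map $(g,w,z_1,\dots,z_m)$ makes $V$ admissible. On $V$ consider the divisors
$$P=E+\{w=\infty\},\qquad Q=\{w=0\}+\sum\{z_i=0\}.$$
Choose a birational morphism $\sigma\colon\widetilde V\to V$, with $\widetilde V$ smooth, such that the ideal $\mathcal O(-P)+\mathcal O(-nQ)$ generates an invertible ideal $\mathcal O(-G)$ on $\widetilde V$. Then $G\le\sigma^*P$ and $G\le n\sigma^*Q$. By (2.5.2),
$$\lambda_G\approx\min\{\lambda_P,n\lambda_Q\}\approx\lambda_P.$$
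Hence
$$\deg G=\deg P=\deg E+h(w).\tag{3.1}$$

The first consequence is unconditional. It says that the curve can be lifted so that almost all of its contact with the divisor is transversal.

**Proposition 3.2.** *Let $E$ be an effective divisor on a smooth admissible variety $(W,g)$, and let $\delta>0$. There are a smooth admissible variety $(W_1,g_1)$ and a surjective morphism $\tau\colon W_1\to W$, with $\tau\circ g_1=g$, such that $\Delta=(\tau^*E)_{\rm red}$ satisfies*
$$\deg\Delta\le\langle N^{(1)}_{g_1}(\Delta,r)\rangle+2\delta.$$

*Proof.* Take $W_1=\widetilde V$. Each component of $\Delta$ occurs in $\sigma^*P$. It therefore occurs in $\sigma^*P-G$ or in $G$, and in the latter case it occurs in $\sigma^*Q$. Since $\Delta$ is reduced,
$$\Delta\le(\sigma^*P-G)+\sigma^*Q.$$
By (3.1), $\deg\Delta\le\deg Q=h(w)+\sum h(z_i)$. Now use (2.5.1) and the equality $N^{(1)}_{g_1}(\Delta,r)=N^{(1)}_g(E,r)$. ∎

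**Proposition 3.3.** *Assume Conjecture A. If $E$ is a simple normal crossings divisor on a smooth admissible variety $(W,g)$, then*
$$\deg(K_W+E)\le\langle N^{(1)}_g(E,r)\rangle.$$

*Proof.* The divisor $P+Q$ has simple normal crossings. Logarithmic forms pull back to logarithmic forms, so every prime divisor $F$ on $\widetilde V$ satisfies
$$\operatorname{ord}_FK_{\widetilde V/V}\ge\operatorname{ord}_F\sigma^*P+\operatorname{ord}_F\sigma^*Q-1.$$
If $F$ occurs in $G$, then $\operatorname{ord}_F\sigma^*Q\ge1$, so the right-hand side is at least $\operatorname{ord}_FG$. Since $K_{\widetilde V/V}$ is effective, it follows that $K_{\widetilde V/V}\ge G$. By (1.2) and (3.1),
$$0\ge\deg K_{\widetilde V}\ge\Bigl(\deg K_W-2h(w)-2\sum h(z_i)\Bigr)+\deg E+h(w).$$
Thus $\deg(K_W+E)\le\langle N^{(1)}_g(E,r)\rangle+3\delta$ by (2.5.1). Let $\delta$ tend to zero. ∎

## §4. Subsheaves of the cotangent sheaf

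We now extend (1.2) from the canonical sheaf to all line subsheaves of tensor powers of $\Omega^1_W$. The first lemma treats sheaves coming from fibrations. Its local computation is the one underlying Campana's orbifold base [C].

**Lemma 4.1.** *Assume Conjecture A. Let $W$ be smooth and admissible, and let $W\dashrightarrow B_0$ be a dominant rational map to a variety of dimension $q\ge1$. Let $\mathcal N\subseteq\Omega^q_W$ be a line subsheaf which agrees generically with the pull-back of $\Omega^q_{B_0}$. Then $\deg\mathcal N\le0$.*

*Proof.* By resolution of singularities, generic smoothness, and flattening [RG], there are a birational morphism $\beta\colon W'\to W$, with $W'$ normal, and a smooth model $B$ of $B_0$ with the following properties. The induced map $\pi\colon W'\to B$ is an equidimensional morphism, and it is smooth over the complement of a simple normal crossings divisor $E$ on $B$. Both $W'$ and $B$ are admissible.

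The generic identification of $\beta^*\mathcal N$ with $\pi^*\mathcal O(K_B+E)$ gives a Cartier divisor $J$ on $W'$ with
$$\beta^*\mathcal N\otimes\mathcal O(J)\cong\pi^*\mathcal O(K_B+E).$$
Locally $J=\operatorname{div}a$, where $\beta^*\theta=a\,\pi^*\omega$ for generators $\theta$ of $\mathcal N$ and $\omega$ of $\mathcal O(K_B+E)$.

Let $F$ be a prime divisor on $W'$. The form $\beta^*\theta$ is regular at a general point of $F$. If $F\not\subseteq\pi^{-1}(E)$, then $\pi^*\omega$ is regular and nonzero there, so $\operatorname{ord}_Fa\ge0$.

If $F\subseteq\pi^{-1}(E)$, then $F$ dominates a component of $E$, by equidimensionality. In suitable analytic coordinates at a general point of $F$, the map $\pi$ is $(x_1^e,x_2,\dots,x_q)$, with $F=\{x_1=0\}$. Hence $\pi^*\omega$ has a pole of order exactly one along $F$, and $\operatorname{ord}_Fa\ge1$.

Since $W'$ is normal, $J$ is effective and its support contains $\pi^{-1}(E)$. Writing $g_B$ for the curve in $B$, we get $\deg J\ge\langle N^{(1)}_{g_B}(E,r)\rangle$. By Proposition 3.3,
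$$\deg\mathcal N=\deg(K_B+E)-\deg J\le0.\qquad∎$$

Let $W$ be smooth and admissible. The degree is nonnegative on ample line sheaves, so it vanishes on numerically trivial ones. It is therefore given by intersection with a class $\alpha\in N_1(W)_{\mathbb R}$. This class is nonnegative on effective divisors, so it lies in the closed movable cone [BDPP].

Define the slope of a nonzero torsion-free sheaf by $\mu(\mathcal F)=\deg(\det\mathcal F)/\operatorname{rank}\mathcal F$. We use two facts, valid for any nonzero real movable class.

1. Harder–Narasimhan filtrations exist. The extreme slopes $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products, taken modulo torsion [GKP].
2. Let $\mathcal G\subseteq T_W$ be a nonzero saturated subsheaf, closed under the Lie bracket, with $\mu_{\min}(\mathcal G)>0$. Then its leaves are algebraic; that is, $\mathcal G$ is generically the relative tangent sheaf of a dominant rational map [CP, Theorem 1.1].

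**Proposition 4.2.** *Assume Conjecture A. Let $W$ be smooth and admissible, and let $\mathcal N$ be a line sheaf with a nonzero map to $(\Omega^1_W)^{\otimes l}$, where $l\ge1$. Then $\deg\mathcal N\le0$.*

*Proof.* We may assume that $\alpha\ne0$. By (1), it suffices to show that $\mu_{\min}(T_W)\ge0$. Suppose otherwise.

Let $\mathcal G$ be the part of the Harder–Narasimhan filtration of $T_W$ with strictly positive slopes; it may be zero. All slopes of $T_W/\mathcal G$ are nonpositive, and at least one is negative. Hence
$$\mathcal N_0=\det(T_W/\mathcal G)^\vee$$
has positive degree. It is a line subsheaf of $\Omega^q_W$, where $q\ge1$ is the rank of $T_W/\mathcal G$.

Suppose that $\mathcal G\ne0$. The bracket induces an $\mathcal O_W$-linear map $\mathcal G\otimes\mathcal G\to T_W/\mathcal G$. This map vanishes by (1), since
$$2\mu_{\min}(\mathcal G)>0\ge\mu_{\max}(T_W/\mathcal G).$$
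By (2), $\mathcal G$ comes from a dominant rational map $W\dashrightarrow B_0$. If $\mathcal G=0$, the same is true with the identity map. In either case Lemma 4.1 gives $\deg\mathcal N_0\le0$, a contradiction. ∎

## §5. Finite ramified coverings

This section proves Theorem 0.3. We describe $Y$ as the pull-back of an algebraic covering, use Proposition 3.2 to compare the two ramification divisors, and apply Proposition 4.2 to a norm.

Let $T=T_{\mathcal A,f}$, normalized to be positive, increasing, and convex in $\log r$. If $T=O(\log r)$, then (0.3.1) is trivial. Otherwise $T(r)/\log r\to\infty$ by convexity.

Suppose that (0.3.1) fails. Then the set of $r$ for which
$$T_{\mathcal L,f}(r)>N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)+\epsilon T(r)$$
has infinite logarithmic measure. We may choose $\mathcal U$ to contain it. Since $T_{\mathcal L,f}=O(T)$, we obtain
$$\langle N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)\rangle+\epsilon\le\langle T_{\mathcal L,f}\rangle<\infty.\tag{5.1}$$

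We may assume that $f^*\mathbb C(X)$ generates the field of meromorphic functions on $Y$ over that on $\mathbb C$. Indeed, the field it generates corresponds to an intermediate covering $Y_0$ through which $f$ factors. Passing to $Y_0$ leaves the characteristic functions unchanged. To compare the other terms, let a point of $Y_0$ have ramification index $e$ over $\mathbb C$. Let the points of $Y$ above it have relative indices $e_j$. Put $\iota=1$ if the point maps into $D$, and $\iota=0$ otherwise. Then
$$\sum_j(ee_j-1+\iota)\ge\Bigl(\sum_je_j\Bigr)(e-1+\iota).$$
So $N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)$ does not increase, and (5.1) is preserved. Let $d=\deg p$.

**Lemma 5.2.** *Let $\delta>0$. There are a smooth admissible variety $(W,g)$, a reduced divisor $\Delta$ on $W$, a normal variety $W'$, a finite surjective morphism $\rho\colon W'\to W$ of degree $d$, a surjective morphism $\varphi\colon W'\to X$, and a holomorphic map $f'\colon Y\to W'$, such that:*

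(i) *$\rho\circ f'=g\circ p$ and $\varphi\circ f'=f$;*

(ii) *for all $a\in\mathbb C$ outside a discrete set, $f'$ maps $p^{-1}(a)$ bijectively onto $\rho^{-1}(g(a))$;*

(iii) *$\rho$ is étale over $W\setminus\Delta$, and $\varphi^{-1}(D)\subseteq\rho^{-1}(\Delta)$;*

(iv) *$\deg\Delta\le\langle N^{(1)}_g(\Delta,r)\rangle+2\delta$.*

*Proof.* Regard generators $x_1,\dots,x_s$ of $\mathbb C(X)$ as functions on $Y$. Some linear combination $u$ of them, with constant coefficients, has degree $d$ over the field of meromorphic functions on $\mathbb C$.

The trace of any polynomial in the $x_i$ has characteristic $O(T)$. By Newton's identities, the coefficients of the minimal polynomial of $u$ lie in $\mathcal M$. By Cramer's rule for the trace form, so do the coordinates of each $x_i$ in the basis $1,u,\dots,u^{d-1}$.

Let $W$ be a smooth model of the field generated over $\mathbb C$ by these coefficients and coordinates. The field $\mathbb C(W)(u)$ has degree $d$ over $\mathbb C(W)$ and contains $\mathbb C(X)$. Let $W'$ be the normalization of $W$ in it. The inclusions of fields define $f'$ and a dominant rational map $\varphi$, and (i) holds. Since $u$ separates the general fibers of $p$, (ii) holds as well.

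The closure of the graph of $\varphi$ is generically finite over $W$. By flattening, its strict transform becomes finite after $W$ is replaced by another smooth birational model. The normalization of this transform is the new $W'$. Thus we may assume that $\varphi$ is a morphism.

Choose an effective divisor $E$ on $W$ containing the branch locus of $\rho$ and the set $\rho(\varphi^{-1}(D))$. Apply Proposition 3.2 to obtain $W_1$ and $\Delta$. The element $u$ still has degree $d$ over $\mathbb C(W_1)$. The normalization of $W_1$ in $\mathbb C(W_1)(u)$ maps to $W'$, and over $W_1\setminus\Delta$ it is the base change of $W'$. Replacing $W$ by $W_1$ therefore preserves (i) and (ii), and gives (iii) and (iv). ∎

For a component $F$ of $\rho^{-1}(\Delta)$, let $e_F$ be its ramification index. Put $\iota_F=1$ if $\varphi(F)\subseteq D$, and $\iota_F=0$ otherwise. Define the Weil divisor
$$\Theta=\sum_F(e_F-1+\iota_F)F.$$
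Since $\Theta\le\rho^*\Delta$, we have
$$0\le\rho_*\Theta\le d\Delta.\tag{5.3}$$

**Lemma 5.4.** *Assuming Conjecture A, we have $d\,\langle T_{\mathcal L,f}\rangle\le\deg\rho_*\Theta$.*

*Proof.* Since $\varphi$ is dominant and $\rho$ is generically étale, pulling back forms gives a nonzero rational map $\varphi^*\mathcal L\dashrightarrow\rho^*\Omega^q_W$. By Lemma 5.2(iii), it is regular outside $\rho^{-1}(\Delta)$.

At a general point of a component $F$ of $\rho^{-1}(\Delta)$, write $\rho$ as $t_1=x_1^e$ and $t_j=x_j$ for $j\ge2$, where $e=e_F$. Then
$$dx_1=\frac{dt_1}{e\,x_1^{e-1}},\qquad\frac{dx_1}{x_1}=\frac{dt_1}{e\,x_1^{e}}.$$
A section of $\Omega^q_X(\log D)$ pulls back to a form with at most a logarithmic pole along $F$, and with no pole if $\iota_F=0$. Hence the poles of the rational map are bounded by $\Theta$.

Choose a nonzero rational section of $\varphi^*\mathcal L$, with divisor $M$. Let $\omega$ be its image, a rational section of $\rho^*\Omega^q_W$. Along every prime divisor, the order of $\omega$ is at least that of $M-\Theta$. The product of the $d$ conjugates of $\omega$ over $\mathbb C(W)$ is a nonzero rational section of $S^d\Omega^q_W$. Along every prime divisor, its order is at least that of $\rho_*(M-\Theta)$. We obtain a nonzero map
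$$\mathcal O(\rho_*M-\rho_*\Theta)\longrightarrow S^d\Omega^q_W\subseteq(\Omega^1_W)^{\otimes qd}.$$
Proposition 4.2 gives $\deg\rho_*M\le\deg\rho_*\Theta$.

Locally over $W$, the divisor $M$ is the divisor of a rational function, and $\rho_*M$ is the divisor of its norm. By Lemma 5.2(ii), the pull-back of this norm to $\mathbb C$ is the product of the values of the function over the fibers of $p$. Comparing counting functions and Weil functions gives $T_{\rho_*M,g}=d\,T_{\mathcal L,f}+O(1)$. ∎

**Lemma 5.5.** *We have $\deg\rho_*\Theta\le d\,\langle N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)\rangle+4d\delta$.*

*Proof.* Let $\Sigma$ be the reduced divisor of points $a\in\mathbb C$ at which $g^*\Delta$ has multiplicity exactly one. For such a point, $\Delta$ is smooth at $g(a)$ and $g$ is transversal to it.

Since $W'$ is normal, over a small polydisc around $g(a)$ it is a disjoint union of polydiscs. Each is mapped by $(x_1,x_2,\dots)\mapsto(x_1^e,x_2,\dots)$ for some $e$. By transversality, the pull-back of this covering to a small disc around $a$ is a disjoint union of discs, one for each polydisc, with the same indices $e$. By Lemma 5.2(ii), this pull-back is the part of $Y$ over the disc.

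If the corresponding component $F$ has $\iota_F=1$, then the center $y$ of the disc satisfies $f(y)\in D$. Writing $e_y$ for the ramification index of $p$ at $y$, we conclude that
$$\operatorname{ord}_ag^*(\rho_*\Theta)\le\sum_{p(y)=a}(e_y-1)+\#\{y\in p^{-1}(a):f(y)\in D\}.$$
Thus the points of $\Sigma$ contribute at most $d\,(N_{{\rm Ram},p}(r)+N^{(1)}_f(D,r))$ to $T_{\rho_*\Theta,g}(r)$.

By (5.3), the other points and the proximity function together contribute at most
$$d\,\bigl(T_{\Delta,g}(r)-N(\Sigma,r)\bigr)+O(1).$$
Since $k\le2(k-1)$ for $k\ge2$, and $m_g(\Delta,r)\ge0$,
$$T_{\Delta,g}(r)-N(\Sigma,r)\le2\bigl(T_{\Delta,g}(r)-N^{(1)}_g(\Delta,r)\bigr).$$
The result follows from Lemma 5.2(iv). ∎

*Proof of Theorem 0.3.* Lemmas 5.4 and 5.5 give
$$\langle T_{\mathcal L,f}\rangle\le\langle N^{(1)}_f(D,r)+N_{{\rm Ram},p}(r)\rangle+4\delta.$$
For $\delta<\epsilon/4$ this contradicts (5.1). ∎

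## §6. Complements

Although Conjecture A mentions neither a divisor nor multiplicities, it implies the following two statements about them. The first is the level-one form of Cartan's theorem. The second is Campana's orbifold form of the Green–Griffiths conjecture.

**Corollary 6.1.** *Assume Conjecture A.*

(i) *Let $H_1,\dots,H_s$ be hyperplanes in general position in $\mathbb P^n$, and let $f\colon\mathbb C\to\mathbb P^n$ have Zariski-dense image. Then for every $\epsilon>0$,*
$$(s-n-1-\epsilon)\,T_{\mathcal O(1),f}(r)\le_{\rm exc}N^{(1)}_f\Bigl(\sum H_i,r\Bigr)+O(\log r).$$

(ii) *Let $D=\sum D_i$ have simple normal crossings on a smooth variety $X$. Let $m_i$ be positive integers such that $K_X+\sum(1-1/m_i)D_i$ is big. Then no transcendental entire curve with Zariski-dense image meets each $D_i$ only with multiplicities at least $m_i$.*

*Proof.* Part (i) is a case of Theorem 0.3. For a curve as in (ii), we would have $N^{(1)}_f(D,r)\le\sum T_{D_i,f}(r)/m_i$. Theorem 0.3 then bounds the characteristic of the big divisor by $\epsilon T_{\mathcal A,f}(r)+O(\log r)$, outside an exceptional set. By bigness and Zariski density, that characteristic is at least $cT_{\mathcal A,f}(r)-O(1)$ for some $c>0$. Taking $\epsilon<c$ contradicts $T_{\mathcal A,f}(r)/\log r\to\infty$. ∎

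**Remark 6.2.** The exceptional sets enter only through the choice of $\mathcal U$. Theorem 0.3 therefore remains true if, in both hypothesis and conclusion, the sets of finite logarithmic measure are replaced by any larger proper ideal of subsets of $[1,\infty)$. The sets of logarithmic density zero are an example.
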